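\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage[all,cmtip]{xy}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\MSpin}{\mathit{MSpin}}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\newcommand{\Hb}{H_{b,\mathrm{dR}}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\asdim}{asdim}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem*{thm*}{Theorem}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
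\numberwithin{equation}{section}

\begin{document}
\title{A converse to Roe's index obstruction\\ for manifolds of bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an analogue of the Gromov--Lawson--Rosenberg conjecture for manifolds of bounded geometry. A uniformly simply connected spin manifold of dimension $n\ge5$ and asymptotic dimension at most $n+4$ has a boundedly equivalent metric of uniformly positive scalar curvature if and only if its index in the real $K$-theory of the uniform Roe algebra vanishes.

We also compute uniform $K$-theory in terms of ordinary $K$-theory and bounded real cochains. For many manifolds this turns the criterion into the existence of a bounded primitive of a differential form.
\end{abstract}

\tableofcontents

\section{Introduction}

Our starting point is the main geometric application of Roe's index theorem \cite{Roe}, in the sharpened form due to Whyte:

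\begin{thm*}[{\cite[Theorem 2.3]{Whyte}}]
Let $M^n$ be a connected spin manifold of bounded geometry and uniformly positive scalar curvature. Then the top-degree part of $\hat A(M)$ vanishes in bounded de Rham cohomology.
\end{thm*}

Behind such results stands the index $\mu_u(D)\in KO_n(C_u^*(M))$ of the Dirac operator in the $K$-theory of the uniform Roe algebra. \v{S}pakula \cite{Spakula} and Engel \cite{Engel,EngelPD,EngelRough} developed uniform $K$-homology and its index theorems in order to understand this class. For a closed, simply connected manifold it is the $\alpha$-invariant, and Stolz \cite{Stolz92} proved that in dimensions at least five there is no other obstruction to positive scalar curvature. We prove the corresponding statement for open manifolds.

Call a manifold of bounded geometry \emph{positive} if it has a metric with $\inf\scal>0$ that is boundedly equivalent to the given one (see Section~\ref{sec:bg}). Call it \emph{uniformly simply connected} if it is connected and for every $r$ there is an $R$ such that every loop in a ball of radius $r$ contracts in the concentric ball of radius $R$.

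\begin{thmintro}[proved in Section~\ref{sec:proofs}]\label{A}
Let $M$ be a uniformly simply connected spin manifold of bounded geometry and dimension $n\ge5$, with $\asdim M\le n+4$.

Then $M$ is positive if and only if $\mu_u(D)=0$ in $KO_n(C_u^*(M))$.
\end{thmintro}

No symmetry, amenability or growth condition is assumed. In particular, the theorem applies to spin universal covers of closed $n$-manifolds whose fundamental group has asymptotic dimension at most $n+4$. The group may have torsion. For closed manifolds themselves the Gromov--Lawson--Rosenberg conjecture already fails for $\Z^4\times\Z/3$ \cite{Schick}. If $\asdim M$ is finite but larger than $n+4$, we get a stable version (Corollary~\ref{cor:stable}).

For a large class of manifolds the criterion can be read off from differential forms.

\begin{thmintro}[proved in Section~\ref{sec:proofs}]\label{B}
Let $M$ be a uniformly simply connected spin manifold of bounded geometry and dimension $n\ge5$. Let $f\colon M\to X$ be a bounded smooth quasi-isometry to a uniformly contractible $k$-manifold of bounded geometry and finite asymptotic dimension, and let $F$ be the preimage of a regular value. Then the following are equivalent:
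\begin{enumerate}
\item $M$ is positive,
\item $\mu_u(D)=0$,
\item $\alpha(F)=0$ in $KO_{n-k}$, and $f_!\hat A(M)=0$ in $\Hb^*(X)$.
\end{enumerate}
\end{thmintro}

Here $f_!$ is the Gysin map, and $k$ is arbitrary. For $X=\R$ the third condition says that $\alpha(F)=0$ and that the integrals of $\hat A(M)$ over the sets $f^{-1}[a,b]$ are bounded. For hyperbolic space $\Hb^p(X)$ vanishes when $p\ge2$, so $\alpha(F)$ is the only obstruction unless $n-k\equiv3\bmod4$.

The passage to differential forms rests on a computation of uniform $K$-theory. It works for every cohomology theory of finite type, and for complex $K$-theory it reads as follows.

\begin{thmintro}[Theorem~\ref{thm:fracture}]\label{C}
For every simplicial complex $L$ of bounded geometry there are a natural Chern character and a long exact sequence
\[\cdots\to K^{q-1}(L;\R/\Z)\to K^q_u(L)\xrightarrow{\ \ch\ }\bigoplus_{p\equiv q\,(2)}H^p_\infty(L;\R)\to K^q(L;\R/\Z)\to\cdots\]
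\end{thmintro}

The outer terms are ordinary, non-uniform groups. This answers the cohomological half of \cite[Question~5.1]{Engel}. It shows that on a contractible manifold Engel's index class is a complete invariant of uniform $K$-homology classes (Corollary~\ref{cor:complete}). It also replaces the Chern character isomorphism of \cite[Section~3.3]{Engel}, which does not hold as stated (Remark~\ref{rem:wrong}).

To put Theorems~\ref{A} and~\ref{B} into context, the closest existence results known to us are those of Block--Weinberger \cite{BW} and Whyte \cite{Whyte}. They concern infinite connected sums, where the obstruction lies in uniformly finite homology of degree zero. Obstructions of higher degree were obtained by Engel \cite{EngelRough} under polynomial growth and contractibility assumptions. Lyko \cite{Lyko} extended uniform index theory to boundary value problems.

The proof of Theorem~\ref{A} has three steps. First we show that the vanishing of $\mu_u(D)$ forces a Thom class to vanish in the uniform $KO$-theory of a thickened nerve of $M$. Second, this uniform theory is the ordinary theory of a compactification, so the bordism class of $M$ is pulled back from a closed manifold. There the theorems of Stolz, Jung and F\"uhring provide representatives with positively curved fibres, and such representatives survive the pull-back. Third, we carry the resulting metric across a bordism of bounded geometry.

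The outline follows the compact case \cite{RS}. The first step is a uniform relative of Yu's theorem \cite{Yu}. Its proof combines the Lipschitz families of Connes--Gromov--Moscovici \cite{CGM} with Witten's deformation \cite{Witten}; see \cite{Dra} for the connection between Lipschitz maps and asymptotic dimension. Theorem~\ref{C} comes down to rounding real cochains, a device used for bounded characteristic classes and in quantitative topology \cite{ABW,CDMW}.

\section{Background material}

We collect here the general position arguments for manifolds of bounded geometry, the definition of the uniform index, and the results on spin bordism that we will quote.

\subsection{Bounded geometry and general position}\label{sec:bg}

Bounded geometry means a positive injectivity radius and bounds on all covariant derivatives of the curvature. Auxiliary manifolds may be disconnected or empty. A smooth map is \emph{bounded} if each of its derivatives of positive order is uniformly bounded in normal coordinates. A \emph{bounded diffeomorphism} is also required to have a bounded inverse, and two metrics of bounded geometry are \emph{boundedly equivalent} if the identity is a bounded diffeomorphism.

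A map is \emph{uniformly proper} if preimages of unit balls are covered by a bounded number of unit balls. A \emph{uniform embedding} is a bounded map $e$ with $d(ep,eq)\ge c\min\{1,d(p,q)\}$ for some $c>0$. Uniform embeddings have uniform tubular neighbourhoods, and uniformly continuous maps can be uniformly approximated by bounded smooth ones; see \cite[Chapter~2]{Eldering} for these techniques. Every manifold of bounded geometry has a bi-Lipschitz triangulation of bounded geometry \cite{Attie}.

We use the following \emph{compactness principle} throughout. The restrictions of bounded maps and metrics to balls of a fixed radius form a $C^\infty$-precompact family, by the theorems of Cheeger--Gromov and Arzel\`a--Ascoli. Suppose that a construction can be carried out for every member of the closure of this family, and that it persists under small perturbations of the data. Then finitely many instances of the construction serve the whole family, so it can be carried out with uniform bounds.

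A map $g$ is \emph{uniformly transverse} to a map $u$ if, for some $\eta>0$, the map $dg_y\oplus du_p$ has a right inverse of norm at most $1/\eta$ whenever $d(g(y),u(p))<\eta$. A function is \emph{uniformly Morse} if its differential is uniformly transverse to the zero section.

\begin{lem}\label{lem:gp}
Let $A$ have bounded geometry. Each of the following can be achieved by a bounded perturbation which is arbitrarily $C^2$-small.
\begin{enumerate}
\item A bounded map from $A$ to a compact manifold $B$ becomes uniformly transverse to a given smooth map from a closed manifold to $B$.
\item A bounded function on $A$ becomes uniformly Morse.
\item Let $e\colon\bigsqcup K\to A$ and $e'\colon\bigsqcup K'\to A$ be bounded, uniformly proper maps on disjoint unions of copies of compact manifolds, with $2\dim K<\dim A$ and $\dim K+\dim K'<\dim A$. Then $e$ becomes a uniform embedding at positive distance from $e'$.
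\end{enumerate}
In 1 and 2 no change is needed on a set if the property already holds on a uniform neighbourhood of it.
\end{lem}

\begin{proof}
For 1 and 2, cover $A$ by small balls with finitely many colours, such that balls of one colour have disjoint doubles. We treat one colour at a time. Suppose that the property holds with constant $\eta$ on the balls already treated. Choose $\delta$ such that perturbations of size $\delta$ preserve it there with constant $\eta/2$. By Sard's theorem, the property can be achieved on a closed ball of the next colour by a perturbation of size less than $\delta$ supported in its double. The property is open, so the compactness principle gives a constant that is the same for all these balls.

For 3, colour the copies of $K$ such that copies of one colour have distant images. Each copy comes close to only boundedly many other copies of $K$ and $K'$. By general position it can be perturbed to an embedding which avoids the copies of $K'$ and the copies of $K$ already treated. We conclude as before.
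\end{proof}

\subsection{The uniform index}

Let $M^n$ be a spin manifold of bounded geometry, and let $D$ be its $\Cl_n$-linear Dirac operator on the graded real Hilbert space $H$ of $L^2$-spinors. We write $C_u^*(M)$ for the norm closure of the operators on $L^2(M;\R)$ with finite propagation and $C_b^\infty$-kernel. The $\Cl_n$-linear operators on $H$ of the same kind generate a graded $C^*$-algebra $\mathfrak A$. It contains $\psi(D)$ for all $\psi\in C_0(\R)$. With $\chi(t)=\max\{-1,\min\{1,t\}\}$ the \emph{uniform index} is
\[\mu_u(D)=[\mathfrak A,\chi(D)]\in KKO(\R,\mathfrak A)\cong KO_n(C_u^*(M)).\]
It depends only on the bounded equivalence class of the metric, and by the Lichnerowicz formula it vanishes if $M$ is positive; cf.\ \cite{Roe,Spakula}.

The next lemma is a version of the familiar relation between vanishing indices and invertible perturbations, cf.\ \cite{LP}.

\begin{lem}\label{lem:gap}
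If $\mu_u(D)=0$, then for some $a$ there is a bounded, odd, self-adjoint, $\Cl_n$-linear operator $A$ of finite propagation on $H\hot\R^{a+1|a}$ such that $D\hot1+A$ is invertible.
\end{lem}

\begin{proof}
Let $\sigma$ be an odd symmetric involution of $\R^{1|1}$. Let $T$ be the direct sum of $D$ and countably many copies of $D\hot1+1\hot\sigma$. The latter operator has square $D^2+1$, so $\chi(T)$ is the sum of $\chi(D)$ and a degenerate cycle on the standard Hilbert module. By Kasparov's stabilization theorem this summand absorbs all degenerate cycles. Hence $\chi(T)$ is operator homotopic to an odd self-adjoint involution \cite{Kasparov}.

Modulo compact operators, such a homotopy is conjugation by a path of even unitaries, and this path lifts. So $\chi(T)+k$ is invertible for an odd self-adjoint $k\in\mathfrak A\hot\mathcal K$. We approximate $k$ by a finite matrix over $\mathfrak A$ and discard the summands it does not involve. Compactly supported even functions of $T$ now give an approximate unit, so we may assume $k=\psi(T)k'\psi(T)$ for such a function $\psi$.

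Put $w(t)=\max\{1,|t|\}^{1/2}$. Then
\[T+w(T)kw(T)=w(T)\big(\chi(T)+k\big)w(T)\]
is self-adjoint and bounded away from zero. It remains to approximate $w(T)kw(T)$, which is a matrix over $\mathfrak A$, by an operator of finite propagation.
\end{proof}

\subsection{Spin bordism and connective $K$-theory}

The Atiyah--Bott--Shapiro orientation gives maps of spectra $\MSpin\to ko\to KO$. The first part of the next theorem is due to Stolz \cite{Stolz94}; see also \cite{KS}. The second is the description of $ko[\frac12]$ by manifolds with singularities, due to Jung and F\"uhring \cite{Fuhring}. Both are explained in \cite[Section~4]{RS}.

\begin{thm}\label{thm:SJF}
Let $Y$ have the homotopy type of a finite complex, and let $\xi\in\Omega^{\mathrm{spin}}_*(Y)$ map to zero in $ko_*(Y)$.
\begin{enumerate}
\item An odd multiple of $\xi$ is represented by a composition $V\to V'\to Y$, where $V\to V'$ is an $\mathbb HP^2$-bundle with structure group $PSp(3)$ over a closed manifold.
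\item There are closed spin manifolds $P_1,\dots,P_r$ of positive scalar curvature such that some multiple $2^s\xi$ vanishes in spin bordism with Baas--Sullivan singularities $P_1,\dots,P_r$.
\end{enumerate}
\end{thm}

The second statement means the following \cite{Baas}. There is a compact spin manifold with corners $W\to Y$ with faces $\partial_0W,\dots,\partial_rW$. The face $\partial_0W$ is disjoint from the others and represents $2^s\xi$. For nonempty $I\subset\{1,\dots,r\}$ there are compatible decompositions $\bigcap_{i\in I}\partial_iW=P_I\times W_I$, where $P_I=\prod_{i\in I}P_i$, and the map to $Y$ is constant along $P_I$.

\section{Uniform cohomology theories and bordism}

In Section~\ref{sec:chern} we associate a uniform cohomology theory to every spectrum and compute it. In Section~\ref{sec:PT} we relate the theory associated to $\MSpin$ to manifolds of bounded geometry.

\subsection{The uniform Chern character}\label{sec:chern}

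For a metric space $X$ let $uX$ be the spectrum of the algebra $C_u(X)$ of bounded, uniformly continuous functions. Maps from $uX$ to a compact metric space are the same as uniformly continuous maps from $X$. For $A\subset X$ the space $uA$ is the closure of $A$ in $uX$, and $u(X\times Z)=uX\times Z$ for compact $Z$.

\begin{defn}
For a spectrum $E$ we put $E_u^q(X,A)=\varinjlim_a\,[S^a\wedge(uX/uA),E_{q+a}]$.
\end{defn}

This is the \v Cech extension of $E$ to compact pairs. It has long exact sequences, depends only on $uX\setminus uA$, and turns inverse limits of compact pairs into direct limits. For complex $K$-theory it is Engel's uniform $K$-theory. If $S$ is uniformly discrete, then $uS$ is the inverse limit of the finite quotients of $S$, and therefore
\begin{equation}\label{eq:cells}
E_u^q(S\times D^e,S\times S^{e-1})=\{\text{maps }S\to\pi_{e-q}E\text{ with finite image}\}.
\end{equation}

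For a simplicial complex $L$ of bounded geometry, $H_\infty^*(L)$ denotes the cohomology of bounded real cochains. If $L$ triangulates a manifold $X$ of bounded geometry, integration identifies it with $\Hb^*(X)$ \cite{AB}.

\begin{thm}\label{thm:fracture}
Let $L$ be a simplicial complex of bounded geometry, and let all $\pi_jE$ be finitely generated. There is a long exact sequence, natural in $L$ and $E$,
\[\cdots\to E^{q-1}(L;\R/\Z)\to E_u^q(L)\xrightarrow{\ch}\bigoplus_pH^p_\infty(L)\otimes\pi_{p-q}E\to E^q(L;\R/\Z)\to\cdots\]
A class in $E^q(L)$ comes from $E_u^q(L)$ if and only if its real character is represented by a bounded cocycle. If $L$ is contractible, then restriction to a point and $\ch$ give an isomorphism
\begin{equation}\label{eq:contractible}
E_u^q(L)\cong\pi_{-q}E\ \oplus\ \bigoplus_{p\ge1}H^p_\infty(L)\otimes\pi_{p-q}E.
\end{equation}
\end{thm}

\begin{proof}
Consider the colourings $\gamma$ of the vertices of $L$ by finitely many colours which are injective on closed stars. Identifying vertices of equal colour maps $L$ onto a finite complex $B_\gamma$, and refining colourings gives an inverse system.

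Any assignment of finitely many labels to the simplices of $L$ factors through some $B_\gamma$: add to the colour of each vertex the labels of the simplices containing it. Hence $\varinjlim C^p(B_\gamma;G)$ is the group of $G$-valued cochains on $L$ with finite image. Moreover, every function in $C_u(L)$ is close to one that is linear on an iterated barycentric subdivision and takes finitely many values on its vertices. Such a function factors through some $B_\gamma$. Thus $uL=\varprojlim B_\gamma$ and $E_u^*(L)=\varinjlim E^*(B_\gamma)$.

Let $V=\pi_*E\otimes\R$, so that there is a cofibre sequence $E\to HV\to E\R/\Z$. For a simplicial complex $Y$ the function spectrum $F(Y_+,HV)$ is naturally the Eilenberg--MacLane spectrum of the cochain complex $C^*(Y;V)$. Cochains pulled back from $B_\gamma$ are bounded, so we get a commutative square of spectra
\[\xymatrix{
\operatorname{hocolim}_\gamma F(B_{\gamma+},E)\ar[r]^-{\ch}\ar[d]&HC^*_\infty(L;V)\ar[d]\\
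F(L_+,E)\ar[r]&HC^*(L;V).}\]

We claim that it is homotopy cartesian. The skeleta give a finite filtration of the square, so it suffices to consider one layer. Let $S$ be the set of $p$-simplices and $G$ a homotopy group of $E$. On homotopy groups the $p$-th layer gives the sequence
\[0\to\{S\to G\text{ with finite image}\}\to G^S\oplus\ell^\infty(S;G\otimes\R)\to(G\otimes\R)^S\to0.\]
The map $G\to G\otimes\R$ has finite kernel, and its image is a lattice. The lattice is discrete, which gives exactness in the middle. It is cocompact, which gives exactness on the right. This proves the claim.

The horizontal cofibres of the square therefore agree, which gives the long exact sequence. The other two statements follow from the Mayer--Vietoris sequence of the square. For the last one we also use that $H^0_\infty(L)=\R$.
\end{proof}

Let $M^m$ be a spin$^c$ manifold of bounded geometry with Dirac operator $D$. By \cite{EngelPD}, the map $\xi\mapsto\xi\cap[D]$ is an isomorphism $K_u^q(M)\to K^u_{m-q}(M)$. The index class of $\xi\cap[D]$ in the sense of \cite{Engel} is $\ch(\xi)\wedge\ind(D)$, and $\ind(D)$ is invertible with leading term $1$. So \eqref{eq:contractible} gives:

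\begin{cor}\label{cor:complete}
If $M$ is contractible, the index class is injective on $K^u_*(M)$. Its image consists of the real bounded de Rham classes whose component of degree zero is an integer.
\end{cor}

\begin{rem}\label{rem:wrong}
In \cite[Section~3.3]{Engel} it is stated that $\ch$ identifies a completed tensor product $K_u^*(M)\mathbin{\bar\otimes}\C$ with bounded de Rham cohomology, where $K_u^*(M)$ is discrete. This fails for $M=\R$. The unitary $u_a(t)=e^{2\pi iat}$ has character $a[dt]$, so $[u_1]$ and $[u_{\sqrt2}]$ are linearly independent over $\Z$. The element $[u_1]\otimes\sqrt2-[u_{\sqrt2}]\otimes1$ has character zero. It is nevertheless nonzero in the completion, because it is detected by any homomorphism $K_u^1(\R)\to\C$ with $[u_1]\mapsto1$ and $[u_{\sqrt2}]\mapsto0$.
\end{rem}

\subsection{Thickenings and the Pontryagin--Thom construction}\label{sec:PT}

Give $\R^m$ its standard cubulation. Let $P$ be a connected cube complex with a cubical map $z\colon P\to\R^m$ that is injective on balls of radius $20$ in the $\ell^\infty$ path metric. For a cube $Q$ of $P$ let $N_Q$ be the closed $\ell^\infty$-neighbourhood of radius $1/3$ of $z(Q)$.

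\begin{defn}
The \emph{thickening} $N$ of $P$ is the union of the $N_Q$, where $N_Q$ and $N_{Q'}$ are glued along $N_{Q\cap Q'}$.
\end{defn}

The map $z$ extends to $N$ and is injective on balls of radius $3$ for the $\ell^\infty$ path metric $d_\infty$. It makes the interior of $N$ a flat, parallelized manifold.

\begin{lem}\label{lem:per}
If $\dim P\le n+4$, then $ko_u^{m-n}(N,\partial N)\to KO_u^{m-n}(N,\partial N)$ is injective.
\end{lem}

\begin{proof}
The hyperplanes $z_i\in\Z\pm\frac13$ cut $N$ into boxes $D^j\times D^{m-j}$, one for each $j$-cube of $P$. If we build $N$ from $\partial N$ in order of decreasing $j$, each box is attached along $D^j\times S^{m-j-1}$. The cofibre $E$ of $ko\to KO$ has $\pi_iE=0$ for $i\ge-3$. By \eqref{eq:cells}, the $j$-cubes contribute to $E_u^{m-n-1}(N,\partial N)$ only through $\pi_{n+1-j}E$, which is zero. So this group vanishes.
\end{proof}

From now on $N^m$ is either a thickening or a spin manifold of bounded geometry with $\partial N=\emptyset$.

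\begin{defn}
A \emph{cycle} over $N$ is a spin manifold $V$ of bounded geometry with a bounded, uniformly proper map $u\colon V\to N$ whose image has positive distance from $\partial N$. A \emph{bordism} of cycles is defined in the same way, with uniform collars.
\end{defn}

Cover a cycle $V^n$ in a uniformly locally finite way by normal charts $x_\alpha$. Choose uniformly bounded cut-off functions $\rho_\alpha$ such that the sets $\{\rho_\alpha=1\}$ still cover. Colour the charts with finitely many colours such that the $u$-images of charts of one colour are at distance at least $1$. Summing $\rho_\alpha\cdot(1,x_\alpha)$ over each colour gives a map
\begin{equation}\label{eq:whitney}
h\colon V\to\R^a
\end{equation}
with bounded image, for which $(u,h)$ is a uniform embedding into $N\times\R^a$.

Its normal bundle $\nu$ is spin. The same summation, applied to local spin frames, gives a bounded classifying map for $\nu$ to a compact manifold $G$, a quotient of a Stiefel manifold by the spin group. The collapse map of a uniform tubular neighbourhood is uniformly continuous and defines
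\[[V]\in\MSpin_u^{m-n}(N,\partial N).\]
We use the same symbol for the images of this class in $ko_u$ and $KO_u$.

The collapse map and the Thom class also define a Gysin map $u_!$ with $u_!1=[V]$. The source of $u$ may be a thickening, taken relative to its boundary; one then embeds a slightly larger thickening. The usual proofs that these constructions are additive, functorial, homotopy invariant and compatible with transverse pull-back only use linear isotopies of embeddings and composition of collapse maps. They therefore apply to bounded homotopies and uniformly transverse pull-backs. On forms we put $f_!\omega=\int_{\R^a}U\wedge\pi^*\omega$, where $U$ is a bounded Thom form of the normal bundle $\pi\colon\nu\to V$.

\begin{lem}\label{lem:PT}
Cycles with the same class in $\MSpin_u^{m-n}(N,\partial N)$ are bordant.
\end{lem}

\begin{proof}
After enlarging $a$ and $G$, the two collapse maps are joined by a uniformly continuous homotopy from $N\times D^a\times[0,1]$ to the Thom space over $G$. We make it stationary near both ends. The preimage of a compact neighbourhood of the zero section has positive distance from $\partial(N\times D^a)\times[0,1]$. There we smooth the homotopy and make it uniformly transverse to $G$, relative to the ends (Lemma~\ref{lem:gp}). By the implicit function theorem, the preimage of $G$ is a uniformly embedded submanifold of bounded geometry with a spin normal bundle. This is the required bordism.
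\end{proof}

\section{From the analytic index to the Thom class}

The goal of this section is the following theorem.

\begin{thm}\label{thm:index}
Let $M^n$ be a simply connected spin manifold of bounded geometry with $\asdim M\le d$ and $\mu_u(D)=0$.

Then there are a thickening $N$ of a complex of dimension at most $d$ and a cycle $\iota\colon M\to N$ such that $\iota$ is a quasi-isometry and $[M]=0$ in $KO_u^{m-n}(N,\partial N)$.
\end{thm}

\subsection{Uniform families of operators}\label{sec:families}

Let $Y_0\subset Y$ be subsets of $N\times[0,1]$. Let $(B_y)_{y\in Y}$ be odd self-adjoint operators with discrete spectrum on a graded real Hilbert space $\mathcal H$. Assume that
\begin{itemize}
\item the resolvents depend uniformly continuously on $y$,
\item the number of eigenvalues in any bounded interval is bounded independently of $y$,
\item the operators $B_y$ with $y\in Y_0$ are uniformly invertible.
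\end{itemize}

The bounded, uniformly continuous maps $Y\to\mathcal H$ form a Hilbert $C_u(Y)$-module. On it $\psi(B)$ is compact for every $\psi\in C_0(\R)$. Indeed, cover $Y$ by small balls with finitely many colours such that balls of one colour are far apart. On each ball approximate $\psi(B_y)$ by a constant operator of rank at most $r$, with $r$ independent of the ball. After multiplication by a partition of unity, each colour contributes a sum of $r$ module operators of rank one.

Hence the family has an index in $KO_u^0(Y,Y_0)$. As always for Fredholm operators on Hilbert modules, this index is additive, homotopy invariant and compatible with excision. It vanishes for a uniformly invertible family.

\subsection{Proof of Theorem~\ref{thm:index}}

\paragraph{Choice of constants.}
Take $A$ from Lemma~\ref{lem:gap}, write $D$ for $D\hot1$, and let $(D+A)^2\ge\kappa>0$. For $m\ge n$ with $m\equiv n\bmod8$, let $\Delta$ be an irreducible graded real module for the Clifford algebra with $n$ skew and $m$ symmetric generators. We work on
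\[\mathcal H=(H\hot\R^{a+1|a})\hot_{\Cl_n}\Delta .\]
Vectors $v\in\R^m$ act on $\mathcal H$ by odd symmetric operators $\hat c(v)$ with $\hat c(v)^2=|v|^2$, and these anticommute with $D$ and $A$.

There is a constant $C_0$, \emph{independent of $m$}, such that every $\varepsilon$-Lipschitz map $v\colon M\to\R^m$ satisfies
\begin{equation}\label{eq:anti}
\|(D+tA)\hat c(v)+\hat c(v)(D+tA)\|\le C_0\varepsilon\qquad(0\le t\le1).
\end{equation}
For $D$ the anticommutator is $\sum_{i\le n}c(e_i)\hat c(\partial_iv)$, of norm at most $n\varepsilon$. For $A$, partition $M$ into Borel sets of diameter at most $1$ in a uniformly locally finite way. Up to an error $\varepsilon$ we may replace $v$ by a step function with values $v_i$. The anticommutator then has blocks $\hat c(v_i-v_j)A_{ij}$. The nonzero blocks have norm $O(\varepsilon)$, and each row and column contains boundedly many of them. This proves \eqref{eq:anti}.

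We fix $\varepsilon>0$ with $C_0\varepsilon<\min\{\kappa,1/16\}$.

\paragraph{The thickening.}
For every $R$ there is a uniformly bounded open cover $(U_i)_{i\in I}$ of $M$ of multiplicity at most $d+1$ such that every $R$-ball lies in some $U_i$. We discard the sets containing no $R$-ball. By bounded geometry the cover is then uniformly locally finite.

Smoothing truncated distance functions gives uniformly bounded functions $\phi_i\colon M\to[0,1]$ supported in $U_i$, with $|d\phi_i|\le C/R$ and $\max_i\phi_i=1$. Here $C$ depends only on $M$. Let $P\subset[0,1]^I$ be the smallest cubical subcomplex containing the image of $\phi=(\phi_i)$. Then $\dim P\le d$, and $\phi\colon M\to P$ is a quasi-isometry.

Colour $I$ with finitely many colours such that sets of one colour are sufficiently far apart. Adding the coordinates of each colour gives a cubical map $z$ which is injective on balls of radius $20$. For large $R$ the composition $z\phi$ is $\varepsilon/4$-Lipschitz, because its differential has norm at most $C\sqrt{d+1}/R$.

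We append further coordinates, which vanish on $P$, to accommodate the map $h$ of \eqref{eq:whitney}. Then we append at least one more, so that the total number $m$ is congruent to $n$ modulo $8$. Let $N$ be the thickening. We rescale $h$ so that $|h|\le1/12$ and $h$ is $\varepsilon/4$-Lipschitz. Then $\iota=(\phi,h,0)\colon M\to N$ is a uniform embedding, a quasi-isometry, and $\varepsilon/2$-Lipschitz. Its image has distance at least $1/4$ from $\partial N$.

\paragraph{The family.}
For $y\in N$ define $v_y\colon M\to\R^m$ by
\[v_y(p)=z(\iota p)-z(y)+\theta(y,p)\,e_m,\qquad\theta(y,p)=\max\{0,\,d_\infty(y,\iota p)-1\}.\]
This map is $\varepsilon$-Lipschitz in $p$ and Lipschitz in $y$. For each $r$ the sets $\{|v_y|\le r\}$ have uniformly bounded diameter.

Suppose that $|v_y(p)|<1/4$. Since $|z_m(y)|\le1/3$ and $z_m(\iota p)=0$, we get $\theta<1$, so $d_\infty(y,\iota p)<2$. The first $m-1$ coordinates of $z(y)$ and $z(\iota p)$ differ by less than $1/4$. Hence $z(y)\in z(N_Q)$ for a cube $Q$ containing $\phi(p)$, and local injectivity of $z$ gives $y\in N_Q$. It follows that $\theta(y,p)=0$. We have shown that
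\begin{equation}\label{eq:well}
|v_y(p)|\ge\min\{\tfrac14,\,d(y,\iota p)\}
\end{equation}
for all $y$ and $p$.

For $t\in[0,1]$ and $\lambda\ge1$ put $B_y=D+tA+\lambda\hat c(v_y)$. By \eqref{eq:anti},
\begin{equation}\label{eq:square}
\|B_ys\|^2\ge\|(D+tA)s\|^2+\lambda^2\big\||v_y|s\big\|^2-\lambda C_0\varepsilon\|s\|^2.
\end{equation}
For $\lambda$ in a bounded interval, this estimate, Rellich's lemma and bounded geometry give the eigenvalue bound required in Section~\ref{sec:families}. On $\partial N$ we have $|v_y|\ge1/4$, so there $B_y$ is uniformly invertible. We obtain an index in $KO_u^0(N,\partial N)$ that is independent of $t$ and $\lambda$.

For $t=\lambda=1$, \eqref{eq:square} gives $B_y^2\ge\kappa-C_0\varepsilon>0$ for all $y$. So the index is zero.

\paragraph{Computation of the index.}
Now let $t=0$. The factor $\R^{a+1|a}$ multiplies the index by $(a+1)-a=1$, so we omit it. Let $\lambda$ be large, and let $\mathcal U$ be the closed tubular neighbourhood of $\iota(M)$ of radius $2\lambda^{-1/2}$. By \eqref{eq:well} and \eqref{eq:square} we have $B_y^2\ge\lambda$ outside its interior. By excision it suffices to compute the index in $KO_u^0(\mathcal U,\partial\mathcal U)$.

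Write $y\in\mathcal U$ as $\iota p+w$ with $w\in\nu_p$, and put $T=d\iota_p$. In normal coordinates $x$ at $p$ we have $v_y=Tx-w+O(|x|^2)$. Choose an orthonormal basis $e_i$ of $T_pM$ with $Te_i=a_i\hat e_i$, where the $\hat e_i$ are orthonormal. The numbers $a_i>0$ are uniformly bounded above and below. The model operator $B_0=\sum c(e_i)\partial_i+\lambda\hat c(Tx)$ satisfies
\[B_0^2=\sum_i\big(-\partial_i^2+\lambda^2a_i^2x_i^2+\lambda a_i\,c(e_i)\hat c(\hat e_i)\big).\]
Its kernel consists of the sections $\exp(-\frac\lambda2\sum a_ix_i^2)\,k$ with $k\in K_p$. Here $K_p$ is the joint $(-1)$-eigenspace of the commuting involutions $c(e_i)\hat c(\hat e_i)$.

The space $K_p$ depends only on the polar part of $T$. It has dimension $2^{(m-n)/2}$, so it is an irreducible graded Clifford module for $\nu_p$. Since $M$ is simply connected, the bundle $K$ is the spinor bundle of $\nu$, possibly with the opposite grading.

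Cut off these Gaussians at a fixed radius, transport them to $M$ in a synchronous frame, and normalize. This gives isometries $J_y\colon K_p\to\mathcal H$ depending uniformly continuously on $y$. We claim that, with constants independent of $y$ and of large $\lambda$,
\begin{equation}\label{eq:witten}
\|B_yJ_y+\lambda J_y\hat c(w)\|\le C_1,\qquad\|B_ys\|\ge c_1\lambda^{1/2}\|s\|\quad\text{for }s\perp\operatorname{im}J_y.
\end{equation}
The first estimate holds because the Gaussians have width of order $\lambda^{-1/2}$, and the largest error term is $\lambda\,O(|x|^2)$.

If the second estimate failed, there would be $\lambda_j\to\infty$, points $y_j$ and unit sections $s_j\perp\operatorname{im}J_{y_j}$ with $\|B_{y_j}s_j\|=o(\lambda_j^{1/2})$. Since $\iota$ is a uniform embedding, \eqref{eq:well} and \eqref{eq:square} give
\[\lambda_j^{-1}\|\nabla s_j\|^2+\lambda_j\big\|\min\{1,d(p_j,\cdot)\}\,s_j\big\|^2=O(1).\]
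Rescale normal coordinates at $p_j$ by $\lambda_j^{1/2}$. Along a subsequence the maps $T_j$ converge, the vectors $\lambda_j^{1/2}w_j$ converge to some $w$, and the $s_j$ converge in $L^2$ to a unit section $s$ on $\R^n$. It satisfies $(B_0-\hat c(w))s=0$ for the limiting model with $\lambda=1$, and it is orthogonal to $\ker B_0$. But $\hat c(w)$ anticommutes with $B_0$, so $B_0s=0$. This contradiction proves \eqref{eq:witten}.

By \eqref{eq:witten}, $B_y$ differs by an operator of norm $O(1)$ from the direct sum of $-\lambda\hat c(w)$ on $K_p$ and an operator on $(\operatorname{im}J_y)^\perp$ that is bounded away from zero by $c_1\lambda^{1/2}-O(1)$. For large $\lambda$ the linear homotopy between the two is uniformly invertible on $\partial\mathcal U$. So the index is the class of $(K,-\hat c(w))$. Up to sign and Bott periodicity this is the Atiyah--Bott--Shapiro Thom class of $\nu$, whose image in $KO_u^{m-n}(N,\partial N)$ is $[M]$. Hence $[M]=0$.\qed

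\section{Metrics of positive scalar curvature}

We first represent bordism classes by positive cycles, and then transfer positivity across a bordism.

\subsection{Positive representatives}

\begin{prop}\label{prop:rep}
Every class $x\in\MSpin_u^q(N,\partial N)$ that maps to zero in $ko_u^q(N,\partial N)$ is represented by a positive cycle.
\end{prop}

\begin{proof}
By continuity of \v Cech theories we have $x=g^*\xi$, where $g\colon(N,\partial N)\to(B,*)$ is a uniformly continuous map to a finite complex and $\xi\in\MSpin^q(B,*)$ maps to zero in $ko^q(B,*)$. The complex $B$ is a retract of a closed spin manifold, namely the double of a regular neighbourhood in Euclidean space. So we may assume that $B$ is such a manifold.

By Poincar\'e duality, $\xi$ corresponds to an element of the kernel of
\[\Omega_*^{\mathrm{spin}}(B\setminus*)\to ko_*(B\setminus*).\]
Suppose that $V\to B\setminus*$ represents it. Make $g$ bounded and uniformly transverse to this map. Then the fibre product $N\times_BV\subset N\times V$ is a cycle representing $x$. An odd number and a power of two are coprime, so it suffices to treat the two kinds of classes in Theorem~\ref{thm:SJF}.

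In the first case $N\times_BV$ is an $\mathbb HP^2$-bundle over $N\times_BV'$. It has a $PSp(3)$-connection pulled back from the closed manifold $V'$. Scale the fibres by a small constant $\delta$. By O'Neill's formula the scalar curvature is $\delta^{-2}\scal(\mathbb HP^2)+O(1)$, so the cycle is positive.

In the second case let $W$ be as described after Theorem~\ref{thm:SJF}. Choose compatible collars of $\partial_1W,\dots,\partial_rW$ with coordinates $t_i$, extended by $1$ outside the collars. By downward induction on $I$, choose a metric on $W$ that is a product on each $[0,1)^I\times P_I\times W_I$, with the given metrics on the $P_i$. Arrange also that the map to $B$ is constant along $P_I$ on this set.

Let $\beta$ be a smooth function with $\beta(0)=2$, with $\beta'<0$ on $[0,\frac14)$ and with $\beta=0$ on $[\frac14,1]$. Then
\[V=\Big\{\sum_i\beta(t_i)=1\Big\}\]
is a closed hypersurface bordant to $\partial_0W$. Put $\chi_i=\chi_0(t_i)$, where $\chi_0$ is a cut-off function equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,1]$. At each point of $V$ some $\chi_i$ equals $1$.

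Near a point with $I=\{i:t_i<1\}$, the manifold $N\times_BV$ is a Riemannian product $Z\times P_I$, and all $\chi_i$ are functions on $Z$. For a large constant $\Lambda$ the local formulas
\[g_\Lambda=\Lambda^2g_Z+\sum_{i\in I}\Lambda^{2-2\chi_i}g_{P_i}\]
agree on overlaps. They define a metric boundedly equivalent to the induced one. The curvature of $Z$ and the derivatives of the $\chi_i$ are uniformly bounded, so the warped product formula gives
\[\scal(g_\Lambda)=\sum_{i\in I}\Lambda^{2\chi_i-2}\scal(P_i)+O(\Lambda^{-2}\log^2\Lambda).\]
All terms of the sum are positive, and one of them equals $\scal(P_i)$. So $\scal(g_\Lambda)$ is uniformly positive for large $\Lambda$.
\end{proof}

\subsection{Uniform surgery}

A \emph{uniform surgery of index $j$} on a manifold $A^n$ of bounded geometry is given by a uniform embedding of a disjoint union of copies of $S^{j-1}\times2D^{n-j+1}$. It replaces each $S^{j-1}\times D^{n-j+1}$ by $D^j\times S^{n-j}$; for $j=0$ it adds a family of spheres. The result has a metric of bounded geometry, canonical up to bounded equivalence.

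\begin{lem}\label{lem:GL}
If a uniform surgery of index $j\ge3$ on $A$ yields a positive manifold $A'$, then $A$ is positive.
\end{lem}

\begin{proof}
We recover $A$ from $A'$ by surgery on the belt spheres, which have codimension $j$. Restrict a metric with $\scal\ge\kappa>0$ on $A'$ to the tubes around these spheres. This gives a precompact family of metrics on $2D^j\times S^{n-j}$.

For $g$ in its closure, the theorem of Gromov--Lawson \cite{GL} gives a metric $g^\#$ of positive scalar curvature on the surgered tube that equals $g$ near the boundary. Fix a cut-off function $\rho$ that equals $1$ near the boundary and is supported where $g^\#=g$. For $g'$ close to $g$, the metric $g^\#+\rho(g'-g)$ has positive scalar curvature and equals $g'$ near the boundary. The compactness principle finishes the proof.
\end{proof}

\begin{prop}\label{prop:bordism}
Let $u\colon M^n\to N$ be a cycle, where $n\ge5$, $M$ is uniformly simply connected and $u$ is a quasi-isometry. If $M$ is bordant to a positive cycle $M'$, then $M$ is positive.
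\end{prop}

\begin{proof}
By Lemma~\ref{lem:gp} the bordism carries a bounded, uniformly Morse function to $[0,1]$ which is linear on the collars. Its critical points are uniformly separated and have Morse charts of uniform size. Outside these charts its gradient is bounded below. After adding small bump functions, constant near each critical point, there are only finitely many critical values and each belongs to a single index. The gradient flow then gives a finite sequence of uniform surgeries
\[M=A_0\leadsto A_1\leadsto\dots\leadsto A_s=M'\]
whose traces are spin bordisms.

The map to $N$ assigns a position to every handle and to every point of every $A_i$. Nearby points have positions at bounded distance. Points untouched by a surgery keep their position up to a bounded error. The parts removed and inserted by a handle lie within bounded distance of its position, and each unit ball contains the positions of boundedly many handles. The modifications below preserve these properties.

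By Lemma~\ref{lem:GL} it suffices to eliminate the steps of index at most $2$. We show how to lower their number by one. Consider the first such step, and let $j$ be its index.

\emph{Moving the step to the front.} Suppose that it is preceded by a step of index $i\ge3$. Its attaching spheres have dimension at most $1$, and the belt spheres of the preceding step have dimension at most $n-3$. By Lemma~\ref{lem:gp}.3 we can move the former to positive distance from the latter. Such a $C^1$-small perturbation extends to a bounded isotopy inside the attaching tubes. We then shrink these tubes and push them radially out of the regions $D^i\times S^{n-i}$. The two surgeries now have disjoint supports and can be interchanged. Repeating this, we may assume that our step is performed on $M$.

\emph{Finding discs.} The attaching spheres bound a bounded, uniformly proper family of discs $D^j\to M$. For $j=0$ choose points of $M$ whose positions are close to those of the handles. For $j=1$ the two feet of a handle have positions at bounded distance. Since $u$ is a quasi-isometry, they are joined in $M$ by an arc of bounded length. For $j=2$ the circles have bounded length, so they contract in balls of a fixed radius. In a triangulation of bounded geometry there are only finitely many combinatorial types of such balls and loops, so the contractions can be chosen uniformly bounded.

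Since $2j<n$, Lemma~\ref{lem:gp}.3 makes the family of discs a uniform embedding, after a further small isotopy of the attaching spheres. We thicken the discs to a uniformly embedded family of $n$-balls $\mathbb B$ and shrink the attaching tubes into these balls.

\emph{Trading the handles.} The trace is spin. For $j=1$ this means that each handle is compatible with the orientation. For $j=2$ it means that the framing of each circle is the one induced by its disc. So in each ball the handle is attached in the standard way up to isotopy. By the compactness principle the isotopies can be chosen uniformly bounded.

The surgery therefore replaces each $\mathbb B$ by $\mathbb B\mathbin\#(S^j\times S^{n-j})$. A trivial surgery of index $n-j\ge3$ has the same effect, and we use it instead. The spin structures can be matched. For $j=0$ use a reflection of the new sphere if necessary. For $j=1$ the two spin structures are interchanged by a twist along the belt sphere. For $j=2$ the spin structure is unique.
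\end{proof}

\subsection{Proofs of the main theorems}\label{sec:proofs}

Proposition~\ref{prop:rep}, Lemma~\ref{lem:PT} and Proposition~\ref{prop:bordism} together give an existence theorem which needs no assumption on the asymptotic dimension.

\begin{thm}\label{thm:exist}
Let $u\colon M^n\to N$ be a cycle, where $n\ge5$, $M$ is uniformly simply connected and $u$ is a quasi-isometry. If $[M]=0$ in $ko_u^{m-n}(N,\partial N)$, then $M$ is positive.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{A}]
If $M$ is positive, then $\mu_u(D)=0$ by the Lichnerowicz formula. Conversely, let $\mu_u(D)=0$. Theorem~\ref{thm:index} gives a quasi-isometry to the thickening $N$ of a complex of dimension at most $n+4$, with $[M]=0$ in $KO_u^{m-n}(N,\partial N)$. By Lemma~\ref{lem:per} the class already vanishes in $ko_u^{m-n}(N,\partial N)$. So Theorem~\ref{thm:exist} applies.
\end{proof}

Let $\mathrm{Bott}$ be a closed, simply connected spin $8$-manifold with $\hat A$-genus one.

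\begin{cor}\label{cor:stable}
Let $M^n$ be a uniformly simply connected spin manifold of bounded geometry with $\mu_u(D)=0$. Then $M\times\mathrm{Bott}^j$ is positive whenever $n+8j\ge\max\{5,\asdim M-4\}$.
\end{cor}

\begin{proof}
Take $N$ from Theorem~\ref{thm:index}. The $KO_u$-class of the cycle $M\times\mathrm{Bott}^j\to N$ is a multiple of $[M]$, so it vanishes. Conclude as in the previous proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
We first show that condition 3 is equivalent to the vanishing of $f_!1\in KO_u^{k-n}(X)$. The restriction of $f_!1$ to a regular value is $\alpha(F)$. The character of the spinor Thom class of $\nu$ is $U\wedge\hat A(\nu)^{-1}$. This identity holds on the Thom space over the compact manifold $G$, and hence also in bounded cohomology after pull-back. The bundle $\nu\oplus TM$ is boundedly isomorphic to $f^*TX\oplus\R^a$. Therefore, up to nonzero constants in each degree,
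\[\ch(f_!1)=f_!\hat A(M)\wedge\hat A(X)^{-1}.\]
The equivalence now follows from \eqref{eq:contractible}.

We already know that 1 implies 2. Assume 2, and let $\iota\colon M\to N$ be given by Theorem~\ref{thm:index}. Since $X$ is uniformly contractible and of bounded geometry, induction over skeleta and smoothing give a bounded quasi-isometry $\bar f\colon N\to X$ and a bounded homotopy from $\bar f\iota$ to $f$. Hence $f_!1=\bar f_!\iota_!1=0$, which is 3.

Assume 3. The map $ko\to KO$ is injective on homotopy groups, so by \eqref{eq:contractible} the map $ko_u^*(X)\to KO_u^*(X)$ is injective. Hence $[M]=0$ in $ko_u^{k-n}(X)$, and Theorem~\ref{thm:exist} gives 1.
\end{proof}

\section{Concluding remarks and open questions}

We end with three problems that our arguments leave open.

Finite asymptotic dimension enters only through Theorem~\ref{thm:index}, which is a statement of Novikov type. Some hypothesis of this kind is to be expected there, since the coarse Novikov conjecture fails for general spaces of bounded geometry \cite{OpenAI}. The numerical bound $n+4$ is used only to pass from $KO$ to $ko$.

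\begin{question}
Does Theorem~\ref{A} hold for all manifolds of finite asymptotic dimension, or is the stabilization in Corollary~\ref{cor:stable} sometimes necessary?
\end{question}

Our notion of positivity requires bounds on the derivatives of the new metric. They are what makes the uniform index an invariant.

\begin{question}
In the situation of Theorem~\ref{B}, which components of $f_!\hat A(M)$ obstruct metrics of uniformly positive scalar curvature that are merely bi-Lipschitz equivalent to the given one?
\end{question}

Finally, we obtained information on \v{S}pakula's analytic groups only for spin$^c$ manifolds, by Poincar\'e duality. The homological half of \cite[Question~5.1]{Engel} can now be made more precise.

\begin{question}
For a simplicial complex $L$ of bounded geometry, is there a natural long exact sequence relating $K^u_*(L)$, the homology $H_*^\infty(L;\R)$ and the locally finite groups $K_*(L;\R/\Z)$?
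\end{question}

\begin{thebibliography}{99}\small
\bibitem{Attie} O.~Attie, \emph{Quasi-isometry classification of some manifolds of bounded geometry}, Math.\ Z.\ 216 (1994).
\bibitem{AB} O.~Attie and J.~Block, \emph{Poincar\'e duality for $L^p$ cohomology}, preprint, 1998.
\bibitem{ABW} O.~Attie, J.~Block and S.~Weinberger, \emph{Characteristic classes and distortion of diffeomorphisms}, J.\ Amer.\ Math.\ Soc.\ 5 (1992).
\bibitem{Baas} N.~A.~Baas, \emph{On bordism theory of manifolds with singularities}, Math.\ Scand.\ 33 (1973).
\bibitem{BW} J.~Block and S.~Weinberger, \emph{Aperiodic tilings, positive scalar curvature, and amenability of spaces}, J.\ Amer.\ Math.\ Soc.\ 5 (1992).
\bibitem{CDMW} G.~Chambers, D.~Dotterrer, F.~Manin and S.~Weinberger, \emph{Quantitative null-cobordism}, J.\ Amer.\ Math.\ Soc.\ 31 (2018).
\bibitem{CGM} A.~Connes, M.~Gromov and H.~Moscovici, \emph{Group cohomology with Lipschitz control and higher signatures}, Geom.\ Funct.\ Anal.\ 3 (1993).
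\bibitem{Dra} A.~Dranishnikov, \emph{On hypereuclidean manifolds}, Geom.\ Dedicata 117 (2006).
\bibitem{Eldering} J.~Eldering, \emph{Normally hyperbolic invariant manifolds: the noncompact case}, Atlantis Press, 2013.
\bibitem{Engel} A.~Engel, \emph{Index theorems for uniformly elliptic operators}, arXiv:1806.02035.
\bibitem{EngelPD} A.~Engel, \emph{Uniform $K$-theory, and Poincar\'e duality for uniform $K$-homology}, J.\ Funct.\ Anal.\ 276 (2019).
\bibitem{EngelRough} A.~Engel, \emph{Rough index theory on spaces of polynomial growth and contractibility}, J.\ Noncommut.\ Geom.\ 13 (2019).
\bibitem{Fuhring} S.~F\"uhring, \emph{A smooth variation of Baas--Sullivan theory and positive scalar curvature}, Math.\ Z.\ 274 (2013).
\bibitem{GL} M.~Gromov and H.~B.~Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann.\ of Math.\ 111 (1980).
\bibitem{Kasparov} G.~Kasparov, \emph{The operator $K$-functor and extensions of $C^*$-algebras}, Math.\ USSR Izv.\ 16 (1981).
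\bibitem{KS} M.~Kreck and S.~Stolz, \emph{$\mathbb HP^2$-bundles and elliptic homology}, Acta Math.\ 171 (1993).
\bibitem{LP} E.~Leichtnam and P.~Piazza, \emph{Dirac index classes and the noncommutative spectral flow}, J.\ Funct.\ Anal.\ 200 (2003).
\bibitem{Lyko} M.~Lyko, \emph{Uniformly elliptic boundary value problems}, arXiv:2602.22748.
\bibitem{OpenAI} OpenAI, \emph{A counterexample to the coarse Novikov conjecture}, preprint, 2026, github.com/openai/math.
\bibitem{Roe} J.~Roe, \emph{An index theorem on open manifolds I, II}, J.\ Differential Geom.\ 27 (1988).
\bibitem{RS} J.~Rosenberg and S.~Stolz, \emph{Metrics of positive scalar curvature and connections with surgery}, in: Surveys on surgery theory, Vol.~2, Ann.\ of Math.\ Stud.\ 149, 2001.
\bibitem{Schick} T.~Schick, \emph{A counterexample to the (unstable) Gromov--Lawson--Rosenberg conjecture}, Topology 37 (1998).
\bibitem{Spakula} J.~\v{S}pakula, \emph{Uniform $K$-homology theory}, J.\ Funct.\ Anal.\ 257 (2009).
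\bibitem{Stolz92} S.~Stolz, \emph{Simply connected manifolds of positive scalar curvature}, Ann.\ of Math.\ 136 (1992).
\bibitem{Stolz94} S.~Stolz, \emph{Splitting certain $\MSpin$-module spectra}, Topology 33 (1994).
\bibitem{Whyte} K.~Whyte, \emph{Index theory with bounded geometry, the uniformly finite $\hat A$ class, and infinite connected sums}, J.\ Differential Geom.\ 59 (2001).
\bibitem{Witten} E.~Witten, \emph{Supersymmetry and Morse theory}, J.\ Differential Geom.\ 17 (1982).
\bibitem{Yu} G.~Yu, \emph{The Novikov conjecture for groups with finite asymptotic dimension}, Ann.\ of Math.\ 147 (1998).
\end{thebibliography}

\end{document}
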